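# Inverse problems for semi-linear wave equations with arbitrarily small sets of sources and receivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider wave equations with a polynomial non-linearity of degree $m\ge2$ on globally hyperbolic manifolds of dimension $1+n\ge3$. Sources are placed in an arbitrary open set. Solutions are recorded on an arbitrary set, which may be a single point of spacetime. We prove that these data determine the manifold, the metric and the coefficients, up to a conformal gauge, on the whole causal diamond between the two sets. For the non-linearity $u^m$ the metric is determined up to isometry unless $(n,m)$ is $(2,5)$, $(3,3)$ or $(5,2)$, and in these three cases we give counterexamples. The analytical part of the proof extracts iterated integrals along a light ray from the self-interaction of one Gaussian beam. The geometrical part uses them to turn every point of the ray into a new source.

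## 1. Introduction

Throughout, $(M,g)$ is a smooth, time oriented, globally hyperbolic manifold of dimension $1+n$, $n\ge2$, with signature $(-,+,\dots,+)$. The causal and chronological futures and pasts of a set $S$ are $J^\pm(S)$ and $I^\pm(S)$. We fix a smooth Cauchy time function $x^0$ and put $\Box_g=-\operatorname{div}_g\nabla^g$.

Feizmohammadi, Lassas and Oksanen [FLO] studied the remote sensing problem, in which non-linear waves are generated in one region and recorded in another. Their regions are tubes around two time-like paths. The source path must continue until it leaves the past of the receiver path, and the receiver path must begin outside the future of the source path. Every point that they recover is therefore joined to both tubes by light rays. We remove these conditions. The two sets may be small and far apart in time, so that most points between them lie on no light ray meeting either set.

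### 1.1. The semi-linear model

We study
$$\Box_gu+N(x,u)=f,\qquad u=0\ \text{ outside }J^+(\operatorname{supp}f),\tag{1.1}$$
where
$$N(x,z)=q_1(x)z+\dots+q_m(x)z^m,\qquad m\ge2.$$
The coefficients are real and smooth, and $q_m$ vanishes nowhere. The solution for a small real source $f\in C_c^\infty(M)$ is denoted by $u_f$.

### 1.2. Source-to-solution map and the natural gauge

Let $\Omega_{\rm in}\subset M$ be open and let $\Omega_{\rm out}\subset M$ be any set. The source-to-solution map sends small $f\in C_c^\infty(\Omega_{\rm in})$ to $u_f|_{\Omega_{\rm out}}$. By finite speed of propagation it depends only on the equation in
$$\mathbb D=I^+(\Omega_{\rm in})\cap I^-(\Omega_{\rm out}).$$

Consider two such systems with the same $n$ and $m$, marked by superscripts $j=1,2$. Fix an isometry $\Psi^{\rm in}:\Omega^{(1)}_{\rm in}\to\Omega^{(2)}_{\rm in}$ preserving time orientation, and a bijection $\Psi^{\rm out}:\Omega^{(1)}_{\rm out}\to\Omega^{(2)}_{\rm out}$. Write $\tilde f=f\circ(\Psi^{\rm in})^{-1}$. The source-to-solution maps *agree* if, for each real $f\in C_c^\infty(\Omega^{(1)}_{\rm in})$ and each $p\in\Omega^{(1)}_{\rm out}$,
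$$u^{(1)}_{\varepsilon f}(p)=u^{(2)}_{\varepsilon\tilde f}(\Psi^{\rm out}(p))\quad\text{for all sufficiently small }\varepsilon .$$

Put $\kappa=\frac{n+3}{n-1}$. If $\Psi^*g^{(2)}=\rho^{4/(n-1)}g^{(1)}$ with $\rho>0$, then
$$\Box_{g^{(1)}}(\rho\,\Psi^*w)=\rho^\kappa\,\Psi^*(\Box_{g^{(2)}}w)+(\Box_{g^{(1)}}\rho)\,\Psi^*w.\tag{1.2}$$
A *gauge equivalence* is a pair $(\Psi,\rho)$ with the following properties. The map $\Psi:\mathbb D^{(1)}\to\mathbb D^{(2)}$ is a diffeomorphism preserving time orientation. It maps $\Omega_{\rm in}^{(1)}\cap\mathbb D^{(1)}$ onto $\Omega_{\rm in}^{(2)}\cap\mathbb D^{(2)}$ and equals $\Psi^{\rm in}$ there. The function $\rho$ is smooth and positive, and
$$\begin{gathered}\Psi^*g^{(2)}=\rho^{4/(n-1)}g^{(1)},\qquad \Psi^*q_1^{(2)}=\rho^{-\kappa}(\Box_{g^{(1)}}+q_1^{(1)})\rho,\\ \Psi^*q_k^{(2)}=\rho^{k-\kappa}q_k^{(1)}\quad(2\le k\le m).\end{gathered}\tag{1.3}$$
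By (1.2), the substitution $u^{(1)}=\rho\Psi^*u^{(2)}$ then carries one equation into the other.

### 1.3. Main results

**Theorem 1.1.** *Let $n\ge2$ and $m\ge2$.*

*(a) If the source-to-solution maps agree, there is a gauge equivalence between $\mathbb D^{(1)}$ and $\mathbb D^{(2)}$.*

*(b) Suppose that the sets $\Omega^{(j)}_{\rm out}$ are open and that $\Psi^{\rm out}$ is a diffeomorphism. Then the maps agree if and only if there is a gauge equivalence such that $\Psi$ maps $\Omega_{\rm out}^{(1)}\cap\mathbb D^{(1)}$ onto $\Omega_{\rm out}^{(2)}\cap\mathbb D^{(2)}$, with $\Psi=\Psi^{\rm out}$ and $\rho=1$ there.*

In (a) the receiver set may be a single point. Nothing is assumed about conjugate or cut points, or about the metric near the receivers.

**Corollary 1.2.** *Let $N^{(1)}=N^{(2)}=z^m$ and suppose that the source-to-solution maps agree. If $(n,m)\notin\{(2,5),(3,3),(5,2)\}$, then $\Psi$ is an isometry. In the three remaining cases $\Psi$ is conformal and $\Box_{g^{(1)}}\rho=0$. In each of them $\mathbb D^{(1)}$ and $\mathbb D^{(2)}$ can fail to be isometric, even for tubes as in [FLO].*

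*Remark 1.* The semi-linear part of [FLO, Theorem 1.1] treats $u^m$ with $m\ge3$ on a diamond slightly smaller than $\mathbb D$. In the arXiv version, uniqueness of the conformal factor is asserted for $(n,m)\ne(3,3)$. Corollary 1.2 shows that $(2,5)$ has to be excluded too; the exponent of the conformal factor in the last computation of [FLO] vanishes for that pair. It also shows that the case $(3,3)$, left open there, has a negative answer.

*Remark 2.* Our proof uses that $\partial_z^mN$ is independent of $z$. We obtain no result for non-polynomial non-linearities or for the quasi-linear model of [FLO].

### 1.4. Recovery of geometry from scalar measurements

We deduce Theorem 1.1 from a statement about weighted averages of the solution. Let $\mathcal H$ be any family of pairs $h=(h^{(1)},h^{(2)})$ of real functions $h^{(j)}\in C_c^\infty(M^{(j)})$. One pair is enough. Put $O^{(j)}=\bigcup_{h\in\mathcal H}I^-(\operatorname{supp}h^{(j)})$.

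**Theorem 1.3.** *Suppose that, for all $h\in\mathcal H$ and all real $f\in C_c^\infty(\Omega^{(1)}_{\rm in})$,*
$$\int h^{(1)}u^{(1)}_{\varepsilon f}\,dV-\int h^{(2)}u^{(2)}_{\varepsilon\tilde f}\,dV=O(\varepsilon^\infty).$$
*Then there is a gauge equivalence between the sets $\mathbb D^{(j)}=I^+(\Omega_{\rm in}^{(j)})\cap O^{(j)}$, and $h^{(1)}=\rho^\kappa\Psi^*h^{(2)}$ on $\mathbb D^{(1)}$ for all $h\in\mathcal H$.*

### 1.5. Previous literature

Multiple-fold linearization, and the use of wave interactions as artificial sources, are due to Kurylev, Lassas and Uhlmann [KLU]. They recovered the conformal class in dimension $1+3$ from data in one tube. Lassas, Uhlmann and Wang [LUW] recovered the metric and non-linear coefficients, and observed the conformal gauge of the cubic equation. Separated tubes and general dimensions were treated in [FLO].

Nursultanov, Oksanen and Tzou [NOT], following [T], reduced the receivers to a time-like curve when $n=m=3$. They recover the conformal structure from sources in a neighborhood of that curve. Testing boundary data against one fixed function appears in [LLPMT].

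For a known metric and data in one tube, the potential was recovered in [FO], and the quadratic equation was treated in [LLPT] by a calculus for beams on intersecting rays. Chen, Lu and Zhang [CLZ] recover non-linearities that are analytic in $u$, a wider class than ours, when the metric is known and there are no cut points.

Like [FO, FLO], we combine Gaussian beams with an adjoint wave, but we do not make beams intersect. Self-interaction of one oscillating wave was used in flat space in [SS, ES]. Lemma 5.2 is a weighted variant of Chen's theorem that iterated integrals determine a regular path [C]. The enlargement of the set of sources is in the spirit of the saturation method of control theory [AS].

### 1.6. Outline of the paper

Section 2 sets up the linearization and a space $\mathcal V$ of adjoint waves. Sections 3 and 4 concern Gaussian beams. Section 5 shows that a linear relation between two values of the functions in $\mathcal V$ propagates along rays. Sections 6 and 7 recover the conformal structure and the coefficients, proving Theorem 1.3. Section 8 proves Theorem 1.1 and Corollary 1.2.

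## 2. Preliminaries

### 2.1. Causality and the forward problem

A *ray* is an inextendible, future pointing, affinely parametrized null geodesic. The symbols $\pm\infty$ denote the ends of its parameter interval. We use standard causality theory [ON]. In particular, $x^0$ runs through $\mathbb R$ along every ray. For compact $K$, the set $J^-(K)$ is closed with interior $I^-(K)$, and $J^-(K)\cap\{x^0\ge c\}$ is compact.

For open $U$, let $U^+$ be the union of the forward half rays starting in $U$. It is open. If $x\in I^-(y)$, a ray through $x$ leaves $I^-(y)$ at a point of $J^-(y)\setminus I^-(y)$, and that point lies on a ray through $y$. So $x$ is joined to $y$ by a null geodesic with at most one break, and
$$I^+(U)=(U^+)^+.\tag{2.1}$$

Let $G_+$ and $G_-$ be the retarded and advanced Green operators of $P=\Box_g+q_1$. The operator $G_\pm$ is continuous on smooth functions supported in $\{\pm x^0\ge c\}$; see [B]. For real $f\in C_c^\infty(M)$, compact $K$ and small $\varepsilon$, the solution $u_{\varepsilon f}$ exists in $I^-(K)$, is unique, and is smooth in $(x,\varepsilon)$. This is the usual small data theory; cf. [KLU, FLO].

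### 2.2. Multiple-fold linearization

Until the end of Section 7 we assume the hypotheses of Theorem 1.3. We work on the disjoint union $M=M^{(1)}\sqcup M^{(2)}$, so that a pair of functions is a function on $M$. We put $O=O^{(1)}\sqcup O^{(2)}$ and
$$\langle a,b\rangle=\int_{M^{(1)}}ab\,dV-\int_{M^{(2)}}ab\,dV.$$
The set $O$ is open, contains its own causal past, and contains $\{h\ne0\}$ for every $h\in\mathcal H$.

Let $\mathbb S$ be the symmetric algebra over $C_c^\infty(M;\mathbb C)$. It is spanned by the *words* $F_1\odot\dots\odot F_k$, including the empty word $1$. A *series* is a linear map $\omega\mapsto\mathbf a[\omega]$ from $\mathbb S$ to $C^\infty(M)$, and its values are its *coefficients*. The coefficient of a word stands for the derivative $\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_k}|_{\varepsilon=0}$ of a quantity depending on the source $\sum\varepsilon_jF_j$.

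Accordingly, series are multiplied by the Leibniz rule, and a function is regarded as a series that vanishes on non-empty words. The operator $\partial_F\mathbf a[\omega]=\mathbf a[F\odot\omega]$ is a derivation.

The Taylor series $\mathbf u$ of the solution of (1.1) satisfies $\mathbf u[1]=0$ and
$$(\Box+N'(\mathbf u))\,\partial_F\mathbf u=F.\tag{2.2}$$
Here and below $N',N'',N^{(k)}$ are derivatives in $z$. For $h\in\mathcal H$, define the adjoint series $\mathbf v=\mathbf v_h$ by
$$(\Box+N'(\mathbf u))\,\mathbf v=h.\tag{2.3}$$
The series $N'(\mathbf u)-q_1$ vanishes on the empty word, so these equations are solved by recursion on the length of the word. We use $G_+$ in (2.2) and $G_-$ in (2.3). Thus the coefficients of $\partial_F\mathbf u$ are supported in $J^+(\operatorname{supp}F)$, and those of $\mathbf v$ in $J^-(\operatorname{supp}h)$. Differentiation and Green's identity give
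$$(\Box+N'(\mathbf u))\,\partial_F\mathbf v=-N''(\mathbf u)\,\mathbf v\,\partial_F\mathbf u,\tag{2.4}$$
$$\langle h,\partial_F\mathbf u\rangle=\langle F,\mathbf v\rangle.\tag{2.5}$$

### 2.3. Admissible sources

Let $\mathcal S$ be the space of pairs $(f,\tilde f)$ with $f\in C_c^\infty(\Omega_{\rm in}^{(1)};\mathbb C)$. Define
$$\mathcal I=\{\omega\in\mathbb S:\ \langle h,\mathbf u[\omega\odot\omega']\rangle=0\text{ for all }h\in\mathcal H\text{ and all words }\omega'\text{ in }\mathcal S\},$$
$$\mathcal V=\operatorname{span}\{\mathbf v_h[\omega]:h\in\mathcal H,\ \omega\in\mathcal I\}.$$
The word $\omega'$ may be empty. By polarization, the hypothesis of Theorem 1.3 says that $1\in\mathcal I$. Both spaces are invariant under complex conjugation, and $\mathcal S\odot\mathcal I\subset\mathcal I$. We call $F\in C_c^\infty(M;\mathbb C)$ *admissible* if $\langle F,v\rangle=0$ for all $v\in\mathcal V$.

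**Lemma 2.1.** *The elements of $\mathcal S$ are admissible. If $F$ is admissible, then $F\odot\mathcal I\subset\mathcal I$.*

*Proof.* Let $\omega\in\mathcal I$. For $F\in\mathcal S$, (2.5) gives $\langle F,\mathbf v[\omega]\rangle=\langle h,\mathbf u[\omega\odot F]\rangle=0$. If $F$ is admissible and $\omega'$ is a word in $\mathcal S$, then $\omega\odot\omega'\in\mathcal I$, and so
$$\langle h,\mathbf u[F\odot\omega\odot\omega']\rangle=\langle F,\mathbf v[\omega\odot\omega']\rangle=0.\qquad\square$$

Hence the unital subalgebra $\mathbb S_0$ generated by the admissible sources lies in $\mathcal I$. Let $\mathcal V_0\subset\mathcal V$ be the span of the $\mathbf v_h[\omega]$ with $\omega\in\mathbb S_0$. Finally, put
$$Z=\{y\in M:v(y)=0\text{ for all }v\in\mathcal V\}.$$
By the support property of $\mathbf v$ and continuity, $M\setminus O\subset Z$.

## 3. Gaussian beams

A *phase* along a ray $\gamma$ is a smooth complex function $\phi$, defined near $\gamma$, such that:

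- $\phi=0$ and $\nabla\phi=\dot\gamma$ on $\gamma$;
- $g(\nabla\phi,\nabla\phi)$ vanishes to infinite order on $\gamma$;
- $\operatorname{Im}\phi$ is locally bounded below by a positive multiple of the squared distance to $\gamma$, in an auxiliary Riemannian metric.

We recall the classical construction [R], [FLO, Section 3]. The quadratic Taylor coefficients of $\phi$ transversal to $\gamma$ solve a Riccati equation. Its solutions with positive definite imaginary part exist along the whole ray and retain that property. The higher coefficients solve linear equations. Together with Borel's lemma, this shows that phases exist, and that a phase given near a compact piece of $\gamma$ extends along all of $\gamma$.

For smooth $a$ we have
$$P(e^{i\lambda\phi}a)=e^{i\lambda\phi}\big(\lambda^2g(\nabla\phi,\nabla\phi)a-i\lambda\mathcal Ta+Pa\big),\qquad \mathcal Ta=2g(\nabla\phi,\nabla a)-(\Box\phi)a.\tag{3.1}$$
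On $\gamma$, $\mathcal T=2\frac d{ds}-\Box\phi$. An *amplitude* is a non-zero solution $A(s)$ of $\mathcal TA=0$ on $\gamma$. It vanishes nowhere.

Let $\mathcal B^k$ consist of the families $(w_\lambda)_{\lambda\ge1}$ in $C^\infty(M)$ for which there are $a_0,a_1,\ldots\in C^\infty(M)$, supported in the domain of $\phi$, such that for every $l$ and every compact $K$,
$$\Big\|w_\lambda-e^{i\lambda\phi}\sum_{j<J}\lambda^{k-j}a_j\Big\|_{C^l(K)}=O(\lambda^{-l})\quad\text{when $J$ is large}.$$
The *symbol* of the family is $a_0\circ\gamma$. It is the $C^\infty$ limit of $\lambda^{-k}w_\lambda\circ\gamma$. At points off $\gamma$ we have $w_\lambda=O(\lambda^{-\infty})$. We write $\mathcal B^k_\pm$ when all $w_\lambda$ and $a_j$ are supported in one set $\{\pm x^0\ge c\}$.

**Lemma 3.1.** *The operator $G_\pm$ maps $\mathcal B^k_\pm$ into $\mathcal B^{k-1}_\pm$. It sends the symbol $b$ to*
$$\tfrac i2A(s)\int_{-\infty}^s\frac bA\quad\text{for }G_+,\qquad -\tfrac i2A(s)\int_s^\infty\frac bA\quad\text{for }G_-.$$

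*Proof.* Let $b_j$ be the terms of the given family. Solve $-i\mathcal Ta_j+Pa_{j-1}=b_j$, with $a_{-1}=0$, to infinite order on $\gamma$. Since $\nabla\phi$ is tangent to $\gamma$, these are linear ordinary differential equations for the Taylor coefficients of $a_j$. We take zero data in the far past or future, and apply Borel's lemma.

The product of $e^{i\lambda\phi}$ with a function vanishing to infinite order on $\gamma$ is $O(\lambda^{-\infty})$ in $C^\infty$. So (3.1) and the continuity of $G_\pm$ give the expansion. The equation for $a_0$ gives the symbol. $\square$

**Lemma 3.2.** *Let $b\in C_c^\infty$ be supported in the domain of $\phi$. Put $F_\lambda=\lambda e^{i\lambda\phi}b$ and $\chi(s)=\frac i2\int_{-\infty}^sb/A$. As $\lambda\to\infty$,*
$$\partial_{F_\lambda}\mathbf u\to\chi A,\qquad \lambda\,\partial_{F_\lambda}\mathbf v\to\tfrac i2A(s)\int_s^\infty\chi\,N''(\mathbf u)\mathbf v\,ds'$$
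*in $C^\infty$ along $\gamma$, coefficient by coefficient. At points off $\gamma$, $\lambda\,\partial_{F_\lambda}\mathbf v\to0$.*

*Proof.* By (2.2) and Lemma 3.1, $\partial_{F_\lambda}\mathbf u[1]\in\mathcal B_+^0$ has symbol $\chi A$. By recursion, the coefficients of non-empty words lie in $\mathcal B_+^{-1}$. Hence the right side of (2.4) has coefficients in $\mathcal B^0_-$, with symbols $-\chi A\,(N''(\mathbf u)\mathbf v)[\omega]$.

By recursion again, the coefficients of $\partial_{F_\lambda}\mathbf v$ lie in $\mathcal B_-^{-1}$. The term $(N'(\mathbf u)-q_1)\partial_{F_\lambda}\mathbf v$ is of lower order and does not affect their symbols, which are then given by Lemma 3.1. $\square$

## 4. Admissible sources that generate Gaussian beams

A *probe* consists of one ray, or of one ray in each $M^{(j)}$, together with $\phi$, $A$ and $b$ as in Lemma 3.2. We require that all $F_\lambda$ are admissible and that $\chi=1$ for $s\ge0$ on each ray. We write $\Gamma$ for the union of the half rays $s\ge0$ of the probe.

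An open set $U$ is *accessible* if every ray with $\gamma(0)\in U$ belongs to a probe.

A *matching* between open sets $U^{(j)}\subset M^{(j)}$ is a pair $(\Psi,\eta)$. Here $\Psi:U^{(1)}\to U^{(2)}$ is a conformal diffeomorphism preserving time orientation, $\eta$ is smooth and nowhere zero, and
$$v=\eta\,\Psi^*v\quad\text{on }U^{(1)},\quad\text{for all }v\in\mathcal V.$$
By Lemma 2.1, $(\Psi^{\rm in},1)$ is a matching. Given a matching, every $F^{(1)}\in C_c^\infty(U^{(1)})$ is completed to an admissible source by
$$F^{(2)}dV=\Psi_*(\eta F^{(1)}dV).\tag{4.1}$$

**Lemma 4.1.** *Open subsets of $Z$ are accessible, and so are both sets of a matching. For a matching, a ray $\gamma_1$ with $\gamma_1(0)=x\in U^{(1)}$ belongs to a probe whose second ray satisfies $\gamma_2(0)=\Psi(x)$ and is tangent there to $\Psi\circ\gamma_1$. The two phases correspond under $\Psi$ near $x$. Locally, the rays and amplitudes can be chosen to depend smoothly on $(x,\dot\gamma_1(0))$.*

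*Proof.* Every source supported in $Z$ is admissible. Choose $b$ concentrated near a point of the ray slightly before $s=0$, so that $\int b/A\ne0$. Then rescale $A$ to obtain $\chi=1$ for $s\ge0$.

For a matching, choose a phase $\phi^{(1)}$ along $\gamma_1$. The eikonal equation is conformally invariant. Hence $\phi^{(1)}\circ\Psi^{-1}$ is a phase near $\Psi(x)$ along the image ray, parametrized by the gradient of this function. Extend it along that ray. Choose $b^{(1)}\geq0$ as before and define the second component by (4.1). If the support is small enough, $\int b/A\ne0$ on both rays.

Locally these choices can be made smoothly in $(x,\dot\gamma_1(0))$. The amplitudes are then obtained from smooth initial data by solving ordinary differential equations. $\square$

## 5. Reduction from the source-to-solution map to iterated integrals

Fix a probe. On $\Gamma$ put
$$\theta=q_mA^{m-2},\qquad\alpha=q_mA^{m-1}.$$
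For $B\in\{A,\bar A\}$ and $\vartheta\in\{\theta,\bar\theta\}$, define on each half ray
$$T_{B,\vartheta}v(s)=B(s)\int_s^\infty\vartheta v\,ds'.$$
Each $v\in\mathcal V$ has compact support on $\Gamma$.

### 5.1. Invariance under Volterra operators

**Proposition 5.1.** *Let $\mu$ be the sum of a locally finite complex measure $\mu_\Gamma$ on $\Gamma$ and finitely many point masses off the rays of the probe. If $\mu$ annihilates $\mathcal V$, then $\mu_\Gamma$ annihilates $T_{B,\vartheta}\mathcal V$.*

*Proof.* Let $\omega\in\mathcal I$. By Lemma 2.1, $F_\lambda\odot\omega$ and $\bar F_\lambda\odot\omega$ belong to $\mathcal I$. So $\mu$ annihilates $\lambda\partial_{F_\lambda}\mathbf v[\omega]$ and $\lambda\partial_{\bar F_\lambda}\mathbf v[\omega]$. These functions are supported in $J^-(\operatorname{supp}h)$. Lemma 3.2 and its complex conjugate show that the functional
$$L(V)=\int_\Gamma B(s)\int_s^\infty V\,ds'\,d\mu_\Gamma(s)$$
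annihilates $(N''(\mathbf u)\mathbf v)[\omega]$ for every $\omega\in\mathcal I$.

Let $C\in\{A,\bar A\}$. We claim that, for $k=2,\dots,m$,
$$L\big(C^{k-2}(N^{(k)}(\mathbf u)\mathbf v)[\omega]\big)=0\quad\text{for all }\omega\in\mathcal I.\tag{5.1}$$
We have just proved this for $k=2$. Assume it for some $k$, and replace $\omega$ by $F_\lambda\odot\omega$ if $C=A$, or by $\bar F_\lambda\odot\omega$ if $C=\bar A$. By Lemma 3.2,
$$\partial_{F_\lambda}(N^{(k)}(\mathbf u)\mathbf v)=N^{(k+1)}(\mathbf u)\mathbf v\,\partial_{F_\lambda}\mathbf u+N^{(k)}(\mathbf u)\,\partial_{F_\lambda}\mathbf v\ \longrightarrow\ A\,N^{(k+1)}(\mathbf u)\mathbf v$$
on $\Gamma$, and the same holds with conjugates. This gives (5.1) for $k+1$. Since $N^{(m)}=m!\,q_m$, the case $k=m$ is the assertion. $\square$

### 5.2. Iterated integrals on two intervals

Let $I=I_1\sqcup I_2$, where $I_j=[0,L_j)$ and $0<L_j\le\infty$. Let $\alpha$ be a smooth, nowhere vanishing complex function on $I$, with restrictions $\alpha_j$. Let $\mathcal A$ be the smallest linear space of functions on $I$ that contains $1$ and is invariant under
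$$a\mapsto\int_0^sa\alpha,\qquad a\mapsto\int_0^sa\bar\alpha.$$
Wherever possible, define $\sigma(s)\in I_2$ for $s\in I_1$ by
$$\int_0^s|\alpha_1|=\int_0^{\sigma(s)}|\alpha_2|.\tag{5.2}$$
The function $\sigma$ is smooth and $\sigma'>0$.

**Lemma 5.2.** *Let $\psi_j$ be compactly supported distributions on $I_j$, smooth near $0$, such that*
$$\int_{I_1}a\psi_1=\int_{I_2}a\psi_2\quad\text{for all }a\in\mathcal A.$$
*If $\psi_1\ne0$, then $\psi_2\ne0$. The numbers $l_j=\max\operatorname{supp}\psi_j$ then satisfy $\sigma(l_1)=l_2$, and*
$$\psi_1/\alpha_1=(\psi_2/\alpha_2)\circ\sigma\quad\text{on }[0,l_1).$$

*Proof.* The space $\mathcal A$ is closed under conjugation. It is also an algebra. This follows by induction on the number of integrations from the identity
$$\Big(\int_0^sa\Big)\Big(\int_0^sb\Big)=\int_0^s\Big(a\int_0^{s'}b+b\int_0^{s'}a\Big)ds'.$$
Let $X:I\to\mathbb C^{\mathbb N}$ list the iterated integrals that span $\mathcal A$, and put $X_j=X|_{I_j}$. By the Stone–Weierstrass theorem:

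$(*)$ a compactly supported measure $\nu$ on $I$ that annihilates $\mathcal A$ satisfies $X_*\nu=0$.

We first show that $X_j$ is injective. On a compact interval, $\int_s^{s'}\alpha\ne0$ whenever $s'-s$ is positive and small enough. So if $X_j$ is not injective there, we can choose $s<s'$ in that interval with $X_j(s)=X_j(s')$ and $s'-s$ minimal. For $a\in\mathcal A$ the primitive of $a\alpha$ lies in $\mathcal A$, so the measure $\alpha\,ds$ on $[s,s']$ annihilates $\mathcal A$. But $X_j$ is injective on $[s,s')$, so the push-forward of this measure is non-zero. This contradicts $(*)$.

Now suppose that the $\psi_j$ are continuous. By $(*)$,
$$X_{1*}(\psi_1ds)=X_{2*}(\psi_2ds).$$
By injectivity, $X_1(\operatorname{supp}\psi_1)=X_2(\operatorname{supp}\psi_2)$. Thus $\psi_2\ne0$, and $X_1(l_1)=X_2(l)$ for some $l$. It follows that $\int_0^{l_1}a\alpha_1=\int_0^la\alpha_2$ for all $a\in\mathcal A$. By $(*)$, the measures $\alpha_1ds$ on $[0,l_1]$ and $\alpha_2ds$ on $[0,l]$ have the same push-forward, and so $X_1([0,l_1])=X_2([0,l])$.

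Therefore $X_2^{-1}X_1$ is an increasing homeomorphism from $[0,l_1]$ onto $[0,l]$. It carries $\alpha_1ds$ to $\alpha_2ds$, and $\psi_1ds$ to $\psi_2ds$. The first property, applied to total variations, shows that it equals $\sigma$. The second gives $l=l_2$. Together they give the stated identity.

For distributions, replace $\psi_j$ by $\alpha_j\int_s^\infty\psi_j$. This preserves the hypothesis and the numbers $l_j$, and gains one derivative. After finitely many steps we reach the continuous case, which includes $\alpha_1=\sigma'\,\alpha_2\circ\sigma$. Differentiating the resulting identity repeatedly recovers the one for $\psi_j$. $\square$

### 5.3. Propagation of two-point relations

**Proposition 5.3.** *Let $y\in\Gamma$, and let $y'$ lie either on $\Gamma$ or off the rays of the probe. Suppose that $v(y)=c\,v(y')$ for all $v\in\mathcal V$. Let $\gamma_1$ be the forward half ray of $\Gamma$ starting at $y$. If $y'\in\Gamma$, let $\gamma_2$ be the one starting at $y'$. Parametrize both from $0$, and write $A_j,\alpha_j$ for the restrictions of $A,\alpha$.*

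*(i) If $c=0$ or $y'\notin\Gamma$, then $\gamma_1\subset Z$.*

*(ii) If $\gamma_1(s)\notin Z$, then $\sigma(s)$ is defined by (5.2), and for all $v\in\mathcal V$*
$$v(\gamma_1(s))=c\,\frac{A_1(s)A_2(0)}{A_1(0)A_2(\sigma(s))}\;v(\gamma_2(\sigma(s))).\tag{5.3}$$

*(iii) If $y\notin Z$ and $y,y'$ lie in the same $M^{(j)}$, then $y=y'$.*

*Proof.* First let $y'\in\Gamma$. For a smooth function $a$ on the disjoint union of the two parameter intervals, define a measure on $\Gamma$ by
$$\mu_{a,\vartheta}(v)=A_1(0)\int_{\gamma_1}a\vartheta v\,ds-cA_2(0)\int_{\gamma_2}a\vartheta v\,ds.$$
We have $(\delta_y-c\delta_{y'})(T_{A,\vartheta}v)=\mu_{1,\vartheta}(v)$. By Fubini's theorem,
$$\mu_{a,\vartheta}(T_{B,\vartheta'}v)=\mu_{a',\vartheta'}(v),\qquad a'=\int_0^sa\vartheta B.$$
Recall that $\theta A=\alpha$ and $\bar\theta\bar A=\bar\alpha$. Proposition 5.1 and induction show that $\mu_{a,\theta}$ and $\mu_{a,\bar\theta}$ annihilate $\mathcal V$ for every $a\in\mathcal A$. So Lemma 5.2 applies, for each $v\in\mathcal V$, to
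$$\psi_1=A_1(0)\,\theta v|_{\gamma_1},\qquad\psi_2=cA_2(0)\,\theta v|_{\gamma_2}.$$
If $y'$ is off the rays, its point mass drops out at the first application of Proposition 5.1. The argument then runs with $\psi_2=0$ on a second copy of the first interval. This proves (i).

In (ii), the lemma gives (5.3) for every $v$ with $v(\gamma_1(s))\ne0$. Such functions span $\mathcal V$.

In (iii), part (i) shows that $y'\in\Gamma$, so the two points are on the same ray. Choose $v$ with $v(y)\ne0$. The supports of $\psi_1$ and $\psi_2$ end at the same point of that ray. Since $\sigma(l_1)=l_2$, the integrals of $|\alpha|$ from $y$ and from $y'$ to this point are equal. Hence $y=y'$. $\square$

*Remark 3.* The only properties of $\mathcal I$ used in this section are its invariance under conjugation and under multiplication by admissible sources. So Proposition 5.3 also holds, with the same probes, for $\mathcal V_0$ and its common zero set.

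## 6. Recovery of the conformal structure

**Lemma 6.1.** *If $U$ is accessible, then $U^+\cap Z=U^+\setminus O$.*

*Proof.* We know that $M\setminus O\subset Z$. Suppose that $y\in U^+\cap O\cap Z$. Let $\gamma$ be a ray that comes from $U$ and has $\gamma(0)=y$. By Proposition 5.3(i), $\gamma(s)\in Z$ for $s\ge0$.

Let $s>0$ be small, and let $\zeta$ be a small future null vector at $\gamma(s)$ whose direction is close to that of $\dot\gamma(s)$. The ray tangent to $\zeta$ also comes from $U$. The same proposition gives $\exp_{\gamma(s)}\zeta\in Z\cap O$.

The map $(s,\zeta)\mapsto\exp_{\gamma(s)}\zeta$ is a local diffeomorphism where $\zeta$ is not parallel to $\dot\gamma(s)$. Indeed, variations of $\zeta$ span the hyperplane orthogonal to the geodesic $c(t)=\exp_{\gamma(s)}t\zeta$. A variation of $s$ through null geodesics gives a Jacobi field $J$ with $g(J,\dot c)=g(\dot\gamma,\zeta)\ne0$. Hence $Z\cap O$ contains a non-empty open set $W$.

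By Lemma 4.1 and Proposition 5.3(i), $W^+\subset Z$. Repeating this and using (2.1) gives $I^+(W)\subset Z$. As $W\subset O$, the open set $I^+(W)$ meets $\{h\ne0\}$ for some $h\in\mathcal H$. This is impossible, because $\mathbf v_h[1]\in\mathcal V$ and $P\mathbf v_h[1]=h$. $\square$

**Proposition 6.2.** *A matching between $U^{(1)},U^{(2)}\subset O$ extends to a matching between $W^{(j)}=(U^{(j)})^+\cap O$, $j=1,2$.*

*Proof.* Call two points *related* if their evaluation functionals on $\mathcal V$ are non-zero and proportional. By Lemma 6.1, $W^{(j)}$ does not meet $Z$.

Two related points $y,y'\in W^{(j)}$ coincide. To see this, assume that $x^0(y)\le x^0(y')$ and take a probe with $y\in\Gamma$. Then $y'$ is on $\Gamma$ or off its rays, and Proposition 5.3(iii) applies.

Every $y\in W^{(1)}$ has the form $\gamma_1(s)$, where $s>0$ and $\gamma_1(0)=x\in U^{(1)}$. Use the probe from Lemma 4.1 and the relation $v(x)=\eta(x)v(\Psi(x))$. By (5.3), $y$ is related to $\gamma_2(\sigma(s))$. That point is outside $Z$, so it belongs to $W^{(2)}$. The same holds with the two manifolds interchanged. Thus being related defines a bijection $\Psi:W^{(1)}\to W^{(2)}$ that extends the given map. The factor of proportionality extends $\eta$.

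Write $\xi=\dot\gamma_1(0)$. Near a given triple $(x,\xi,s)$, choose the probes smoothly and put
$$\pi_1(x,\xi,s)=\gamma_1(s),\qquad\pi_2(x,\xi,s)=\gamma_2(\sigma(s)).$$
Both maps are smooth submersions. This holds because the geodesic flow is a local diffeomorphism of the bundle of null vectors, $(x,\xi)\mapsto(\gamma_2(0),\dot\gamma_2(0))$ is a diffeomorphism, and $\sigma'>0$. We have $\Psi\circ\pi_1=\pi_2$. Composing with local sections, and using (5.3), shows that $\Psi$, $\Psi^{-1}$ and $\eta$ are smooth.

The tangents at $y$ of the rays coming from $U^{(1)}$ fill an open subset of the future null cone. Since $\Psi(\gamma_1(s))=\gamma_2(\sigma(s))$, the differential of $\Psi$ maps them to future null vectors. For $n\ge2$, a quadratic form that vanishes on an open piece of the null cone is a multiple of $g$. So $\Psi^*g$ is a multiple of $g$, and the factor is positive because the two signatures agree. Hence $\Psi$ is conformal and preserves time orientation. $\square$

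Apply Lemma 6.1 to the two sets of the matching $(\Psi^{\rm in},1)$. It shows that $\Psi^{\rm in}$ maps $\Omega^{(1)}_{\rm in}\cap O$ onto $\Omega^{(2)}_{\rm in}\cap O$. Now apply Proposition 6.2 twice. By (2.1), and since $O$ contains its past, we obtain **a matching between $\mathbb D^{(1)}$ and $\mathbb D^{(2)}$** that extends $(\Psi^{\rm in},1)$ on these sets.

## 7. Recovery of the coefficients and proof of Theorem 1.3

Consider any matching between $U^{(1)},U^{(2)}\subset O$, and define $\rho>0$ by $\Psi^*g=\rho^{4/(n-1)}g$. On $U^{(1)}$ put
$$\tilde{\mathbf u}=\rho\,\Psi^*\mathbf u,\qquad\tilde N(x,z)=\rho^\kappa N(\Psi(x),z/\rho)-\rho^{-1}(\Box\rho)z.$$

**Lemma 7.1.** *(i) The function $\eta/\rho$ is locally constant.*

*(ii) Suppose that the common zero set of $\mathcal V_0$ has no interior point in $U^{(1)}$. Then, on $U^{(1)}$,*
$$N'(\mathbf u)=\tilde N'(\tilde{\mathbf u})\ \text{ on }\mathbb S_0,\qquad h=\eta\rho^{\kappa-1}\Psi^*h\ \text{ for all }h\in\mathcal H.$$

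*Proof.* (i) Take a probe as in Lemma 4.1. By (5.3) and the uniqueness of related points, $\eta$ is a constant multiple of $A_1/\Psi^*A_2$ along $\gamma_1$ near $s=0$. Insert $w=e^{i\lambda\phi}a$ in (1.2) and compare the terms of order $\lambda$. This shows that $\rho\Psi^*A_2$ solves the same transport equation as $A_1$. So $\eta/\rho$ has zero derivative in every null direction.

(ii) Restrict all series to $\mathbb S_0$, where $\mathbf v=\eta\Psi^*\mathbf v$. By (i), (1.2) and (2.3),
$$\mathbf r\,\mathbf v=h-\eta\rho^{\kappa-1}\Psi^*h,\qquad\mathbf r:=N'(\mathbf u)-\tilde N'(\tilde{\mathbf u}).\tag{7.1}$$
By continuity, it suffices to prove that $\mathbf r(y)=0$ whenever $\mathbf v_h(y)\ne0$ for some $h$.

Series evaluated at $y$ have no zero divisors, since on the words in finitely many sources they are ordinary formal power series. Also, $\mathbf u(y)$ has a non-zero linear term: take $F^{(1)}=P\psi$ with $\psi\in C_c^\infty(U^{(1)})$ and $\psi(y)\ne0$, and complete it by (4.1). As $q_m(y)\ne0$, it follows that $N''(\mathbf u)(y)\ne0$.

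Suppose that $\mathbf r(y)\ne0$. Take a ray with $\gamma(0)=y$, a small $\delta>0$, and any $\chi\in C_c^\infty((0,\delta))$. Choose $b$ with $b\circ\gamma=-2iA\chi'$. Its support can be taken so close to $\gamma(\operatorname{supp}\chi)$ that it misses $J^-(y)$ and its image under $\Psi$ misses $J^-(\Psi(y))$. Complete $\lambda e^{i\lambda\phi}b$ to an admissible source $F_\lambda$ by (4.1).

By causality, $\partial_{F_\lambda}\mathbf r(y)=0$. Differentiating (7.1) gives $\mathbf r(y)\,\partial_{F_\lambda}\mathbf v(y)=0$, and hence $\partial_{F_\lambda}\mathbf v(y)=0$. By Lemma 3.2,
$$\int\chi\,N''(\mathbf u)\mathbf v\,ds=0.$$
Since $\chi$ is arbitrary, $N''(\mathbf u)\mathbf v$ vanishes on $\gamma((0,\delta))$, and therefore at $y$. This is a contradiction. $\square$

*Proof of Theorem 1.3.* Take the matching on $\mathbb D^{(1)}$ constructed in Section 6. Every component of $\mathbb D^{(1)}$ meets $\Omega^{(1)}_{\rm in}$, where $\eta=\rho=1$. So $\eta=\rho$ by Lemma 7.1(i).

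Suppose that $\mathcal V_0$ vanishes at some $y\in\mathbb D^{(1)}$. The set $\mathbb D^{(1)}$ is accessible. By Remark 3, $\mathcal V_0$ vanishes on the half rays from $y$, and then on the half rays from their points in $\mathbb D^{(1)}$. Hence it vanishes on $I^+(y)\cap O$. This open set meets some $\{h\ne0\}$, contradicting $P\mathbf v_h[1]=h$.

So Lemma 7.1(ii) applies. It gives $h=\rho^\kappa\Psi^*h$ and $N'(\mathbf u)=\tilde N'(\tilde{\mathbf u})$.

Let $F$ be given by (4.1), which now reads $F^{(1)}=\rho^\kappa\Psi^*F^{(2)}$. By (1.2) and (2.2), the series $\partial_F\mathbf u$ and $\partial_F\tilde{\mathbf u}$, restricted to $\mathbb S_0$, solve the same linear equation on $\mathbb D^{(1)}$. The sets $\mathbb D^{(j)}$ are causally convex, hence globally hyperbolic, and both solutions are supported in $J^+(\operatorname{supp}F^{(1)})$. They are therefore equal.

Thus $\mathbf u=\tilde{\mathbf u}$ and $N'(\mathbf u)=\tilde N'(\mathbf u)$ on the words in such sources. At each point $\mathbf u$ has a non-zero linear term, so the polynomials $N'$ and $\tilde N'$ coincide. As $N$ and $\tilde N$ vanish at $z=0$, we get $N=\tilde N$. This is (1.3). $\square$

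## 8. Proof of Theorem 1.1

### 8.1. Open sets of receivers

We prove (b). Suppose that the maps agree. Apply Theorem 1.3 to all pairs with
$$h^{(1)}\in C_c^\infty(\Omega^{(1)}_{\rm out}),\qquad h^{(2)}dV=\Psi^{\rm out}_*(h^{(1)}dV).$$
Then $O^{(j)}=I^-(\Omega^{(j)}_{\rm out})$. In the identity $h^{(1)}=\rho^\kappa\Psi^*h^{(2)}$, let the supports shrink to a point in either manifold. This shows that $\Psi$ maps $\Omega_{\rm out}^{(1)}\cap\mathbb D^{(1)}$ onto $\Omega_{\rm out}^{(2)}\cap\mathbb D^{(2)}$ and equals $\Psi^{\rm out}$ there. Since $\Psi^*dV=\rho^{\kappa+1}dV$, we also have $h^{(1)}=\rho^{\kappa+1}\Psi^*h^{(2)}$ there. Hence $\rho=1$ on that set.

Conversely, suppose that such a gauge equivalence exists, and let $p\in\Omega^{(1)}_{\rm out}$. If $p\notin\mathbb D^{(1)}$, both measured values are zero. Otherwise choose $p'\in I^+(p)\cap\mathbb D^{(1)}$. On $\mathbb D^{(1)}\cap I^-(p')$, the functions $u^{(1)}_{\varepsilon f}$ and $\rho\Psi^*u^{(2)}_{\varepsilon\tilde f}$ solve the same equation and have past compact supports. Their difference solves a homogeneous linear wave equation, so it vanishes. $\square$

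### 8.2. Point receivers

We prove (a) by constructing smooth pairs $h$ to which Theorem 1.3 applies. Fix $p_1\in\Omega_{\rm out}^{(1)}$ and put $p_2=\Psi^{\rm out}(p_1)$. In Section 2 take the single distribution $h=\delta_{p_1}+\delta_{p_2}$, with $O^{(j)}=I^-(p_j)$. The coefficients of $\mathbf v$ are now distributions, and Lemma 2.1 is unchanged.

Let $\Sigma$ be the union of all rays through $p_1$ or $p_2$. It is closed and has measure zero. Let $\Lambda$ consist of the non-zero covectors at $p_1,p_2$ and the null covectors tangent to those rays. We use two standard facts [DH]. First, the wave front set of $G_\pm f$ is contained in the union of $\operatorname{WF}(f)$ and the flowout of its null covectors. Second, $G_-\delta_p$ is singular along every past null geodesic from $p$.

By the first fact, the coefficients of $\mathbf v$ have wave front sets in $\Lambda$, and in particular are smooth off $\Sigma$. We now define $Z$ as the common zero set of $\mathcal V$ in $M\setminus\Sigma$. We take all accessible sets and matchings outside $\Sigma$, so that the rays of our probes miss $p_1$ and $p_2$. For such a ray $\gamma$, the conormal bundle is disjoint from $\Lambda$, and $\mathbf v$ can be restricted to $\gamma$.

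Let $\mathcal M$ be the span of the point masses off $\Sigma$ and of the measures $1_{s\ge s_0}a(s)\,ds$ on $\gamma$, where $a$ is smooth and $\gamma(s_0)\notin\Sigma$.

**Lemma 8.1.** *The limits for $\lambda\partial_{F_\lambda}\mathbf v$ in Lemma 3.2 hold after integration against any $\mu\in\mathcal M$.*

*Proof.* Fix a word, and collect the coefficients of $\mathbf v$ on its subwords into a vector $\vec v$. Multiplication by $N'(\mathbf u)$ becomes a smooth matrix $Q$. Shrink the domain $\mathcal O$ of $\phi$ so that $(\Box+Q)\vec v=0$ in $\mathcal O$ and $\mathcal T$ is elliptic on $\Lambda$ over $\mathcal O$. This is possible because a null covector annihilates $\dot\gamma$ only if it is tangent to $\gamma$.

Let $\mathcal C$ consist of the distributions $B\vec v+\psi$, where $\psi\in C_c^\infty(\mathcal O)$ and $B$ is a matrix pseudodifferential operator of order zero with kernel compactly supported in $\mathcal O\times\mathcal O$. For $V\in\mathcal C$ put
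$$\beta_\lambda(V)=\int(\Box+Q)_-^{-1}(e^{i\lambda\phi}V)\,d\mu,$$
where the inverse is the advanced one. By (2.4) and the expansion of $\partial_{F_\lambda}\mathbf u$, it suffices to show that $\lambda\beta_\lambda(V)\to\int_\gamma a\,d\mu$. Here $a$ solves $-i\mathcal Ta=V$ on $\gamma$ and vanishes for large $s$. For smooth $V$ this follows from Lemma 3.1, as in the proof of Lemma 3.2.

By duality, $\beta_\lambda(V)$ is the pairing of $KV$ with $e^{i\lambda\phi}$, where $K$ is the retarded solution of the transposed system with source $\mu$. The wave front set of $K$ lies in the union of the conormal bundle of $\gamma$, finitely many cotangent fibers off $\Sigma$, and their null flowouts. So it is disjoint from $\Lambda$, and the product $KV$ is defined.

The Fourier transform estimate defining this product [H, Section 8.2] bounds its order in terms of the local Sobolev orders of $K$ and $V$. All elements of $\mathcal C$ lie in one Sobolev space. Consequently there is an exponent $r$, independent of $V\in\mathcal C$, such that
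$$\beta_\lambda(V)=O(\lambda^r).\tag{8.1}$$
The finite order of $K\vec v$ also disposes of the remainders in the expansion of $\partial_{F_\lambda}\mathbf u$.

Let $E$ be a properly supported scalar parametrix for $-i\mathcal T$ near $\Lambda$, of order $-1$. Then $V=-i\mathcal TV'+V''$, with $V'=EV$ and $V''\in C_c^\infty(\mathcal O)$. The commutator $[\Box+Q,EB]$ has order zero, and $(\Box+Q)\vec v=0$. Hence $(\Box+Q)V'\in\mathcal C$. Formula (3.1) now gives
$$\beta_\lambda(V)=\beta_\lambda(V'')+\lambda^{-1}\int_\gamma V'\,d\mu-\lambda^{-1}\beta_\lambda((\Box+Q)V')+O(\lambda^{-\infty}).$$
Starting from (8.1) and iterating, we obtain $\beta_\lambda=O(\lambda^{-1})$ on $\mathcal C$. Multiplying the last formula by $\lambda$ then gives the required limit. $\square$

Suppose that the points $y,y'$ of Proposition 5.3 are off $\Sigma$. Then all measures in its proof belong to $\mathcal M$, and so do the measures defining the corresponding functionals $L$ in Proposition 5.1. Moreover, Lemma 5.2 was proved for distributions. Thus Proposition 5.3 and Remark 3 remain valid for points off $\Sigma$. In (i), the conclusion is that $\mathcal V$ vanishes on $\gamma_1$ in the sense of distributions. We complete the proof in four steps.

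*Step 1: non-vanishing.* The space $\mathcal V_0$ cannot vanish on a non-empty accessible set $W\subset O\setminus\Sigma$. Otherwise it would vanish on all half rays from $W$. Such a ray leaves $I^-(p_j)$ at a point of a past null geodesic from $p_j$. A neighborhood of that point is foliated by rays coming from $W$. So $\mathbf v[1]=G_-h$ would vanish near a point of its singular support.

The first part of the proof of Lemma 6.1 takes place in a small neighborhood of $y$, and produces exactly such a set $W$. Hence that lemma holds at points off $\Sigma$. We also see that the hypothesis of Lemma 7.1(ii) holds for every matching in $O\setminus\Sigma$.

*Step 2: matchings on a dense set.* Take a matching in $O\setminus\Sigma$, and consider the triples $(x,\xi,s)$ in the proof of Proposition 6.2 for which $\pi_1\in O\setminus\Sigma$. By Step 1, $\sigma$ and $\pi_2$ are defined near each of them. As $\pi_2$ is a submersion, we have $\pi_2\notin\Sigma$ on an open dense set of these triples. Near any triple in that set, the proof of Proposition 6.2 gives a matching between neighborhoods of $\pi_1$ and $\pi_2$ in $O\setminus\Sigma$.

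Start with $\Psi^{\rm in}$ on the open dense subset of $\Omega^{(1)}_{\rm in}\cap O$ where neither a point nor its image lies in $\Sigma$, and apply this construction twice. By (2.1), we obtain local matchings between subsets of $I^+(\Omega_{\rm in}^{(j)})\cap I^-(p_j)$, $j=1,2$, whose domains cover a dense subset of the first set. Interchanging the manifolds gives the same for the second.

*Step 3: smooth pairs.* For each of these matchings, Lemma 7.1 gives $N'(\mathbf u)=\tilde N'(\tilde{\mathbf u})$ on $\mathbb S_0$. Take a probe starting at $y\in U^{(1)}$. Apply $\partial_{F_\lambda}$ and let $\lambda\to\infty$, and repeat this $m-2$ times in all. At $y$ we obtain
$$A_1^{m-2}N^{(m-1)}(\mathbf u)=(\rho A_2)^{m-2}\tilde N^{(m-1)}(\tilde{\mathbf u}).$$
The two sides are affine in $\mathbf u$ and $\tilde{\mathbf u}$, with non-zero slopes, and $\mathbf u[1]=\tilde{\mathbf u}[1]=0$. Hence $\mathbf u=c\,\tilde{\mathbf u}$ on $\mathbb S_0$, for a nowhere vanishing function $c$ on $U^{(1)}$.

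Locally $c=\mathbf u[F]/\tilde{\mathbf u}[F]$ for a real admissible $F$, so $c$ is real and smooth. Since $\mathcal S\subset\mathbb S_0$, the hypothesis of Theorem 1.3 holds for every real pair with
$$h^{(1)}\in C_c^\infty(U^{(1)}),\qquad h^{(2)}dV=\Psi_*(c\rho h^{(1)}dV).$$

*Step 4: conclusion.* Let $\mathcal H$ be the family of all pairs so obtained, as $p_1$ ranges over $\Omega_{\rm out}^{(1)}$. Their supports lie in $\mathbb D^{(j)}=I^+(\Omega_{\rm in}^{(j)})\cap I^-(\Omega_{\rm out}^{(j)})$ and cover a dense subset of it. Therefore the diamonds that Theorem 1.3 associates with $\mathcal H$ are exactly these sets, and that theorem proves (a). $\square$

### 8.3. Proof of Corollary 1.2

For $N^{(j)}=z^m$, the conditions (1.3) on the coefficients reduce to $\rho^{m-\kappa}=1$ and $\Box_{g^{(1)}}\rho=0$. If $m\ne\kappa$, then $\rho=1$. The integer solutions of $m=\kappa=1+4/(n-1)$ are the three listed pairs.

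Now let $m=\kappa$, and let $g^{(1)}$ be the Minkowski metric on $\mathbb R^{1+n}$, with coordinates $(t,x)$. Take the paths
$$\mu_{\rm in}(t)=(t,0),\quad0\le t\le2,\qquad\mu_{\rm out}(t)=(t,10e_1),\quad9\le t\le11.$$
They satisfy the conditions of [FLO], since $\mu_{\rm out}(11)\notin I^+(\mu_{\rm in}(2))$ and $\mu_{\rm in}(0)\notin J^-(\mu_{\rm out}(9))$. Let $\Omega_{\rm in}$ and $\Omega_{\rm out}$ be thin tubes around them.

The function $\tau=t+x^1$ takes values in $[0,2]$ on the first path and in $[19,21]$ on the second. Choose a non-zero $\beta\ge0$ in $C_c^\infty((10,11))$, and put
$$\rho=1+\beta(\tau),\qquad g^{(2)}=\rho^{4/(n-1)}g^{(1)}.$$
Then $\Box_{g^{(1)}}\rho=0$, and $\rho=1$ on both tubes. By Theorem 1.1(b), the source-to-solution maps agree.

With $\varphi(\tau)=\rho^{-2/(n-1)}$, the Ricci tensor of $g^{(2)}$ is $(n-1)\varphi^{-1}\varphi''\,d\tau^2$. The function $\tau$ takes every value in $(0,21)$ on $I^+(\mu_{\rm in}(0))\cap I^-(\mu_{\rm out}(11))$. So $g^{(2)}$ is not flat on this set, while $g^{(1)}$ is. $\square$
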